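\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Int}{Int}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}

\begin{document}

\title{On minimal volume of non-spin 5-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed oriented inessential 5-manifold with non-spin universal covering has a polarized $T$-structure, and hence zero minimal volume. This settles the case left open by Paternain and Petean and answers Gromov's question on simply connected manifolds in dimension five. We also show that the minimal volume vanishes for all Stein fillable manifolds of dimension at least five.
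\end{abstract}

\maketitle

\section{Introduction}

The minimal volume was defined by M.~Gromov in~\cite{G1}. In even dimensions the Euler characteristic and the Pontryagin numbers give lower bounds for it. For simply connected manifolds of odd dimension these numbers vanish, and so does the simplicial volume. This leads to a question which goes back to~\cite{G1}.

\smallskip
{\bf Gromov's Question.} {\it Is the minimal volume of every closed simply connected manifold of odd dimension equal to zero?}

\begin{defn}\cite{G1}
The {\em minimal volume} $\MinVol(M)$ of a closed smooth manifold $M$ is the infimum of the volumes of Riemannian metrics on $M$ with sectional curvature in $[-1,1]$.
\end{defn}

In dimension three the answer is positive by the Poincar\'e Conjecture. In dimension five, Paternain and Petean~\cite{PP} used Barden's classification~\cite{Ba} to prove the vanishing for simply connected spin manifolds, for the nontrivial $S^3$-bundle over $S^2$, for the Wu manifold $SU(3)/SO(3)$, and for connected sums of these. They left the remaining non-spin manifolds open. These are the manifolds for which the least order of a class in $H_2(M)$ with $w_2\ne0$ is $2^j$, $2\le j<\infty$. Koll\'ar~\cite{Ko} later showed that none of them has a circle action without fixed points. As far as we know, this case has remained open. We settle it, and we allow an arbitrary fundamental group.

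\begin{thm}\label{A}
Let $M$ be a closed oriented inessential 5-manifold with non-spin universal covering. Then $M$ has a polarized $T$-structure, and $\MinVol(M)=0$.
\end{thm}

It follows that Gromov's Question has a positive answer in dimension five. Inessentiality cannot be omitted, since a connected sum with a hyperbolic summand has positive minimal volume~\cite{G1}.

In higher dimensions we obtain the following.

\begin{thm}\label{B}
Let $W$ be a compact orientable $(2k+2)$-manifold, $k\ge2$, built from handles of index $\le k+1$. Then $\partial W$ has a polarized $T$-structure, and $\MinVol(\partial W)=0$.
\end{thm}

This applies to all simply connected 7-manifolds with torsion free $\pi_2$. It does not answer Gromov's Question in full in any dimension above five. It is false for $k=1$, when $\partial W$ can be any closed orientable 3-manifold.

The plan of the proof of Theorem~\ref{A} comes from the work of Daher and Dranishnikov~\cite{DD} on macroscopic dimension. They join a non-spin manifold to a simpler one by a bordism, use a sphere with $w_2\neq0$ to do surgery on the bordism, and then carry the desired property from one end to the other. This use of a non-spin sphere has its origin in~\cite{GL}; see also~\cite{BD}. To deal with the double points of spheres in a 4-manifold, they pass to a finite cover. In our setting the spheres are immersed in the 4-dimensional orbit space of a circle action, and the coordinate along the orbits separates their sheets. This gives the main new ingredient, a middle dimensional surgery theorem for polarized $T$-structures (Theorem~\ref{surgery}).

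\section{Preliminaries}

All manifolds and actions are smooth. A {\em framed $k$-link} is a finite disjoint union of embedded $k$-spheres with trivialized normal bundle.

\subsection{$T$-structures}
A {\em $T$-structure} on a manifold is a finite open cover with a nontrivial torus action on each member, such that the intersections are invariant and the actions commute on them. It is {\em polarized} if the actions are locally free and, on each intersection, the orbits of the torus which they generate have constant dimension (see~\cite{PP}).

\begin{thm}[Cheeger--Gromov \cite{CG}]\label{CG}
A closed manifold with a polarized $T$-structure has zero minimal volume.
\end{thm}

We work with a special kind of polarized $T$-structure.

\begin{defn}
A {\em circle atlas} is a finite open cover by {\em charts} $V_i$, each with a circle action generated by a vector field $X_i$, such that:

(a) $V_i\cap V_j$ is invariant under both actions, and they commute there;

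(b) on each nonempty intersection $V_{i_1}\cap\dots\cap V_{i_r}$, $r\ge1$, the fields $X_{i_1},\dots,X_{i_r}$, listed without repetitions, are linearly independent at every point.
\end{defn}

The {\em pure part} of a chart $V_0$ is the complement in $V_0$ of the closure of the other charts. It is open and invariant.

\begin{prop}\label{book}
Let $V$ be a compact manifold whose boundary has a circle atlas. Then $\partial(V\times D^2)$ has a circle atlas in which $V\times S^1$ lies in the pure part of a chart with a free action.
\end{prop}
\begin{proof}
Take the complement of $\partial V\times\{0\}$ with the rotation of $D^2$. Add the products of the charts of $\partial V$ with the open disk of radius $1/2$.
\end{proof}

For a planar surface $V$ this gives a circle atlas on a connected sum of any number of copies of $S^1\times S^2$.

We call a circle action on a $(2k+1)$-manifold {\em tame} in two cases. Either it is free, or $k=2$ and every nontrivial isotropy group is $\Z_2$, acting on the 4-dimensional slice by $\tau=\mathrm{diag}(1,1,-1,-1)$.

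\subsection{Inessential manifolds and bordism}
Let $u:M\to B\pi$ classify the universal covering of a closed $n$-manifold $M$. The manifold is {\em inessential} if $u$ is homotopic to a map into the $(n-1)$-skeleton. For oriented $M$ this implies $u_*[M]=0$ in $H_n(B\pi)$. The universal covering is non-spin if and only if $w_2(M)$ is nonzero on some class in $\pi_2(M)$.

\begin{prop}\label{AH}
Let $M$ be a closed oriented inessential 5-manifold with fundamental group $\pi$. Then in the oriented bordism group $\Omega_5(B\pi)$ we have
$$[M,u]=[S^1\times\C P^2,\,g\circ\mathrm{pr}_1]+\epsilon\,[SU(3)/SO(3),\,\mathrm{const}]$$
for some loop $g:S^1\to B\pi$ and some $\epsilon\in\{0,1\}$.
\end{prop}
\begin{proof}
The groups $\Omega_0,\dots,\Omega_5$ are $\Z,0,0,0,\Z,\Z_2$. The last two are generated by $\C P^2$ and $SU(3)/SO(3)$. By the Atiyah--Hirzebruch spectral sequence, the kernel of $\Omega_5(B\pi)\to H_5(B\pi)$ comes from $H_1(B\pi;\Omega_4)$ and $H_0(B\pi;\Omega_5)$.
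\end{proof}

\subsection{Handles}
We need the following case of a theorem of Wall.

\begin{thm}[\cite{W}]\label{Wall}
Let $W$ be a compact connected 6-manifold and let $M$ be a component of $\partial W$. If the pair $(W,M)$ is 2-connected, then $W$ is obtained from $M\times[0,1]$ by attaching handles of index $\ge3$.
\end{thm}

The next fact is standard. Its Stein analog is due to Cieliebak~\cite{Ci}.

\begin{prop}\label{split}
A connected orientable $(2k+2)$-dimensional handlebody with handles of index $\le k$, $k\ge 2$, has the form $V\times D^2$, where $V$ is a $2k$-dimensional handlebody with handles of index $\le k$.
\end{prop}
\begin{proof}
The claim is clear for the union of the 0- and 1-handles. Suppose that a handle is attached to $V\times D^2$ along a framed $q$-sphere, $1\le q\le k-1$. The pair $(V,\partial V)$ is $(k-1)$-connected and the pair $(V\times D^2,\partial(V\times D^2))$ is $(k+1)$-connected. So the sphere is homotopic in $\partial(V\times D^2)$ to a sphere in $\partial V\times\{0\}$. By general position the latter is embedded and the two spheres are isotopic. The normal bundle in $\partial V$ has rank $2k-1-q>q$, so the framing comes from a framing in $\partial V$. Hence the new handle is the product of $D^2$ with a handle attached to $V$.
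\end{proof}

\subsection{A note on compression}
The following is the case of line fields in the normal deformation theorem of Rourke and Sanderson~\cite{RS}. It is a form of Gromov's theorem on directed embeddings~\cite{G2}.

\begin{thm}\label{compress}
Let $S$ be a closed submanifold of codimension $\ge2$ in a manifold $O$, let $e$ be a nowhere zero normal field on $S$, and let $X$ be a nowhere zero vector field on $O$. Suppose that $e$ and $X|_S$ are homotopic through nowhere zero sections of $TO|_S$. Then there is an isotopy of $S$ with its normal field, at the end of which $e=X|_S$.
\end{thm}

\section{Proof of the main theorems}

We begin by putting a link in a normal form with respect to a circle action.

\begin{lemma}\label{normal}
Let $S$ be a framed $k$-link in a $(2k+1)$-manifold $O$, $k\ge2$, with a tame circle action. After an isotopy of the framed link, there are an open ball $D\subset\R^k$ of radius $<1/2$ centered at $0$, and a local diffeomorphism
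$$\Phi:S\times D\times S^1\to O,$$
equivariant for the rotation of the last factor, with the following properties.

{\rm(1)} The restriction of $\Phi$ to $S\times\{(0,1)\}$, with the product framing, is the given framed link.

{\rm(2)} There is a finite set of points $p\in S$ with disjoint coordinate balls $B_p=\{|x|<1\}$ centered at them. It carries an involution $p\mapsto p'$ and numbers $\lambda_p\in S^1\setminus\{1\}$ with $\lambda_{p'}=\lambda_p^{-1}$. Two distinct triples have the same image under $\Phi$ exactly when, in these coordinates, they are
$$(x,v,t)\in B_p\times D\times S^1\quad\text{and}\quad(v,x,\lambda_pt)\in B_{p'}\times D\times S^1$$
for some $p$, with $x\in D$.

{\rm(3)} The case $p'=p$ occurs only for $k=2$.
\end{lemma}

\begin{proof}
Let $X$ generate the action and let $e_0,\dots,e_k$ be the framing. Two nowhere zero sections of a bundle of rank $2k+1$ over $S$ are homotopic. So by Theorem~\ref{compress} we may assume that $e_0=X$.

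After a small perturbation, the part of $S$ in the free orbits projects to the $2k$-dimensional orbit manifold as an immersion whose only multiple points are transverse double points. If $k=2$, we also make $S$ transverse to the 3-dimensional union of the non-free orbits, so that it meets finitely many of them, once each. At such a point $S$ projects to a surface germ $P$ in the slice. Its tangent plane is the graph of a linear map from the $(-1)$-eigenspace of $\tau$ to the $(+1)$-eigenspace. Generically this map is invertible, which means that $P$ is transverse to $\tau P$. In particular, double points do not accumulate there, and so their number is finite.

Consider a double point, with preimages $p\neq p'$. Choose coordinates $(x,y,t)\in\R^k\times\R^k\times S^1$ near its orbit in which $X=\partial_t$ and the two sheets are
$$\{y=0,\ t=a(x)\}\quad\text{and}\quad\{x=0,\ t=b(y)\},\qquad a(0)=1.$$
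Since $S$ is embedded, $\mu=b(0)\ne1$. After dividing $t$ by $a(x)b(y)/\mu$, the sheets become $\{y=0,t=1\}$ and $\{x=0,t=\mu\}$. Put $\lambda_p=\mu^{-1}$.

Now consider a point $p$ on a non-free orbit. Let $h$ be a submersion from the slice to $\R^2$ with zero set $P$. Then $x=h\circ\tau$ and $y=h$ are coordinates on the slice near $0$. A neighborhood of the orbit becomes the quotient of $\R^2\times\R^2\times S^1$ by $(x,y,t)\sim(y,x,-t)$, and the sheet is $\{y=0,t=a(x)\}$ with $a(0)=1$. After dividing $t$ by $a(x)a(y)$, the sheet is $\{y=0,t=1\}$. Put $p'=p$ and $\lambda_p=-1$.

We take these neighborhoods disjoint, and so small that they meet no other part of $S$. We rescale them to contain $\{|x|,|y|\le2\}$. After reflecting coordinates if necessary, we can deform $e_1,\dots,e_k$ to be the fields $\partial/\partial y_i$ on the sheets $y=0$ and $\partial/\partial x_i$ on the sheets $x=0$. Choose an invariant metric which is the flat product metric in these neighborhoods, and set
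$$\Phi(x,v,t)=t\cdot\exp_x\Big(\sum v_ie_i\Big).$$
In the coordinates above, $\Phi$ is $(x,v,t)$ on the sheet through $p$. If $p'\ne p$, it is $(v,x,\mu t)$ on the sheet through $p'$. For a sufficiently small ball $D$ it is a local diffeomorphism with no coincidences other than those in~(2).
\end{proof}

Next we describe the piece which will be glued in. Let $B=\{|b|<1\}\subset\R^k$. Let $\Delta\subset S^1\times\{|b|<1/4\}$ be a small round closed ball centered at $(1,0)$. Surgery on $S^k\times S^1\times B$ along $S^k\times\{(1,0)\}$ with the product framing gives
$$Y=S^k\times\big((S^1\times B)\setminus\Int\Delta\big)\ \cup\ D^{k+1}\times\partial\Delta .$$

\begin{lemma}\label{model}
The manifold $Y$ has a circle atlas in which only one chart meets the end $\{|b|>1/2\}$, and this chart contains the end. Its action on the end is the rotation of the factor $S^1$ for odd $k$, and the scalar action on $B\subset\C^{k/2}$ for even $k$.
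\end{lemma}

\begin{proof}
Let $k$ be even. The scalar action on $B$ preserves $\Delta$, so it extends to $Y$. It is free outside its fixed set $Z$. This set is a cylinder $S^k\times[0,1]$ capped by two disks, so $Z=S^{k+1}$. The normal bundle of $Z$ is the product with $\C^{k/2}$ over each of the three pieces, and the gluing maps are constant. So $Z$ has a small invariant neighborhood of the form $S^{k+1}\times B'$, with the scalar action on the ball $B'$. The charts are $Y\setminus Z$ with the scalar action and $S^{k+1}\times B'$ with the Hopf action on the first factor.

Let $k$ be odd. The first chart is $\{|b|>1/3\}$, with the rotation of $S^1$. The second is the complement of $\{|b|\ge1/2\}\cup(\{0\}\times\partial\Delta)$, with the scalar action on $S^k$ and $D^{k+1}\subset\C^{(k+1)/2}$. The third is $\Int D^{k+1}\times\partial\Delta$, with the Hopf action on $\partial\Delta=S^k$.

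In both cases the actions on each overlap are free actions on different factors of a product.
\end{proof}

\begin{thm}\label{surgery}
Let $N$ be a closed $(2k+1)$-manifold, $k\ge2$, with a circle atlas $V_0,\dots,V_m$. Suppose that the action on the pure part $O$ of $V_0$ is tame. Then the result of surgery on any framed $k$-link $S\subset O$ has a circle atlas.
\end{thm}

\begin{proof}
The idea is to replace the given action near the orbits through $S$ by a small rotation in the normal directions. At a double point the rotations of the two sheets commute. Once the given action has been removed, the coordinate $t$ is available to separate the sheets.

Take $\Phi$ from Lemma~\ref{normal}. Let the circle act on $\R^k=\C\times\R^{k-2}$ by rotation of $\C$, and let $C\subset D\cap(\C\times\{0\})$ be a nontrivial orbit. Choose invariant tubular neighborhoods $A'\subset A$ of $C$ in $D$, with $A'$ closed and $A$ open, on which the action is free. We regard them also as subsets of each ball $B_p$.

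Let $J\subset S^1$ be an arc around $1$ with $J\cap\lambda_pJ=\emptyset$ for all $p$. Then $\Phi$ is injective on $S\times D\times J$. Choose an invariant tubular neighborhood $T=S^1\times B$ of $C\times\{1\}$ with closure $\overline T\subset A'\times J$. Put
$$T_0=S^1\times\{|b|\le1/2\},\qquad G=\Phi(S\times T),\qquad K=\Phi(S\times T_0).$$
For $v_0\in C$, the link $\Phi(S\times\{(v_0,1)\})$ with the product framing is isotopic to the given one. So the surgered manifold $N'$ is obtained by replacing each component of $G$ by a copy of $Y$. The ends of these copies are identified with $G\setminus K$.

We cover $N'$ by the charts $V_1,\dots,V_m$, the charts of Lemma~\ref{model}, and the following sets, where $S_*$ is the complement in $S$ of the balls $\{|x|\le1/2\}\subset B_p$:
\begin{align*}
V_0'&=V_0\setminus\Phi(S\times A'\times S^1),\\
U_*&=\Phi(S_*\times A\times S^1)\setminus K,\\
U_p&=\Phi(B_p\times A\times S^1)\setminus\big(K\cup\Phi(B_{p'}\times\overline T)\big)&&\text{if }p'\ne p,\\
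U_p&=\Phi(B_p\times A\times S^1)\setminus K&&\text{if }p'=p.
\end{align*}
These sets are open and they do cover. Indeed, a point of $\Phi(S\times A'\times S^1)\setminus G$ lies in $U_*$ or in some $U_p$, unless it belongs to $\Phi(B_{p'}\times(\overline T\setminus T))$ with $p'\neq p$. In that case it lies in $U_{p'}$.

Denote by $R_v$ and $R_x$ the generators of the rotations of the coordinates $v\in D$ and $x\in B_p$. On $V_0'$ we keep the given action, generated by $\partial_t$. On $U_*$, and on $U_p$ with $p'\ne p$, we use $R_v$; here $\Phi$ is injective. On $U_p$ with $p'=p$ we use $R_x+R_v$, which is compatible with the identification $(x,v,t)\sim(v,x,-t)$.

The chart $U_*$ is clearly invariant. In $B_p\times A\times S^1$ the chart $U_p$ is given by the conditions $(v,t)\notin T_0$ and $(x,\lambda_pt)\notin\overline T$, with $T_0$ in place of $\overline T$ if $p'=p$. So it is invariant as well.

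The overlaps among $V_0',V_1,\dots,V_m$ are the old ones, and the overlaps inside $Y$ were treated in Lemma~\ref{model}. By Lemma~\ref{normal}(2), the remaining nonempty overlaps are as follows in the coordinates $(x,v,t)$.

\smallskip
(i) $V_0'\cap U_*=\{x\in S_*,\ v\in A\setminus A'\}$ and $V_0'\cap U_p=\{x\in B_p\setminus A',\ v\in A\setminus A'\}$.

(ii) $U_*\cap U_p=\{x\in B_p,\ |x|>1/2,\ v\in A,\ (v,t)\notin T_0\}$.

(iii) If $p'\ne p$, then $U_p\cap U_{p'}=\{x,v\in A,\ (v,t)\notin\overline T,\ (x,\lambda_pt)\notin\overline T\}$. In the coordinates of the sheet through $p$, the action of $U_{p'}$ is generated by $R_x$.

(iv) The chart containing the ends of the copies of $Y$ meets $U_*$ in $S_*\times(T\setminus T_0)$, and it meets $U_p$ in $B_p\times(T\setminus T_0)$.
\smallskip

In each case the set is invariant under the two actions involved, and they commute. This proves (a).

To check (b), note that $R_v$ does not vanish for $v\in A$. The field $R_x$ does not vanish on the sets (iii). For $k=2$ it does not vanish on the sets (ii) either. Hence outside $G$ the distinct generators at a point form a subset of one of the independent triples
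$$\{\partial_t,\ R_v,\ R_x\},\qquad\{\partial_t,\ R_v,\ R_x+R_v\},$$
or of the independent pairs $\{\partial_t,R_v\}$ and $\{\partial_t,R_x+R_v\}$.

The set $G\setminus K$ misses $V_0'$ and the sets (iii). If $k$ is odd, all the generators on it are equal to $R_v$. If $k$ is even, the generator from Lemma~\ref{model} is nonzero and tangent to the factor $B$ of $S\times S^1\times B$. The other generators are tangent to $S\times S^1$, and they are independent as above. This proves (b).
\end{proof}

The non-spin condition enters through the following lemma.

\begin{lemma}\label{bordism}
Let $M$ and $N$ be closed connected oriented 5-manifolds with non-spin universal coverings and fundamental group $\pi$. Suppose that their classifying maps represent the same element of $\Omega_5(B\pi)$. Then for some $r$ the manifold $M$ is obtained from $N\#r(S^2\times S^3)$ by surgery on a framed 2-link.
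\end{lemma}

\begin{proof}
Let $W$ be a bordism over $B\pi$. Since $\pi$ is finitely presented, after 0- and 1-surgeries we may assume that $W$ is connected and that both ends induce isomorphisms on $\pi_1$. Then $\pi_2(W,M)$ is the first possibly nonzero homology group of a complex of finitely generated free $\Z\pi$-modules, so it is finitely generated. Lift its generators to classes $\alpha_i\in\pi_2(W)$.

Choose $\sigma\in\pi_2(M)$ with $w_2(\sigma)\ne0$. Adding $\sigma$ to $\alpha_i$ does not change its image in $\pi_2(W,M)$, so we may assume that $w_2(\alpha_i)=0$. Then the $\alpha_i$ are represented by disjoint embedded spheres with trivial normal bundles. As $\dim W=6$, surgery on them preserves $\pi_1(W)$ and replaces $\pi_2(W)$ by its quotient by the submodule generated by the $\alpha_i$. Thus we may assume that $(W,M)$ is 2-connected.

By Theorem~\ref{Wall}, $W$ is obtained from $N\times[0,1]$ by attaching handles of index $\le3$. Since $\pi_1(N)\to\pi_1(W)$ is onto, we can cancel the 0-handles and trade the 1-handles for 3-handles. Since this map is injective, the attaching circles of the 2-handles bound disjoint embedded disks in $N$. Taking the sum of such a disk with a sphere on which $w_2\ne0$ changes the framing which the disk induces on its boundary. So the disks can be chosen to induce the attaching framings. Hence the level above the 2-handles is $N\#r(S^2\times S^3)$, and the 3-handles are attached to it along a framed 2-link.
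\end{proof}

We call a circle action on a closed 5-manifold {\em admissible} if its fixed set is a nonempty union of circles and the action is tame on the complement.

\begin{prop}\label{models}
For $M$ as in Proposition~\ref{AH} there is a closed connected oriented 5-manifold $N$ with fundamental group $\pi$ and non-spin universal covering, which is bordant to $M$ over $B\pi$, such that $N\#r(S^2\times S^3)$ has an admissible action for every $r\ge0$.
\end{prop}

\begin{proof}
We use four admissible actions.

On $S^1\times\C P^2$ let $z$ act on the second factor by $[a:b:c]\mapsto[a:zb:z^2c]$. There are three fixed circles. The other non-free points have $b=0$ and isotropy $\Z_2$.

Realize $SU(3)/SO(3)$ as the space of symmetric matrices $s\in SU(3)$. Let $z$ act by $s\mapsto dsd$, where $d=\mathrm{diag}(z,z^{-1},1)$. The non-free points form the 3-manifold $s_{13}=s_{23}=0$. Their isotropy is $\Z_2$, except on the fixed circle where also $s_{11}=s_{22}=0$.

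On $S^1\times S^4$ use the scalar action on the first factor of $\C^2\times\R\supset S^4$. On $S^2\times S^3$ rotate $S^2$ and the first coordinate of $S^3\subset\C^2$. Each of these two actions has two fixed circles with normal weights $(1,1)$ and is free elsewhere.

Take the disjoint union of the manifolds on the right hand side of the formula in Proposition~\ref{AH}. Add one copy of $S^1\times S^4$ for each element of a nonempty finite generating set of $\pi$, mapped to $B\pi$ through the corresponding loop. The union is bordant to $M$ over $B\pi$.

We modify it by equivariant surgeries in the free part, replacing
$$S^j\times D^{4-j}\times S^1\quad\text{by}\quad D^{j+1}\times S^{3-j}\times S^1,\qquad j=0,1.$$
Every component has a fixed point, so all orbits are null-homotopic. The trace of such a surgery is obtained from the new manifold by attaching cells of dimension $\ge3$. So by van Kampen's theorem, a surgery with $j=0$ joining two components forms the free product of their fundamental groups, and a surgery with $j=1$ kills the class of the chosen loop. Any class in $\pi_1$ can be killed in this way, since the non-free points have codimension $\ge2$ and the orbit space of the free part is an oriented 4-manifold.

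First we connect the components. Then we kill finitely many normal generators of the kernel of the resulting epimorphism onto $\pi$. The map to the aspherical space $B\pi$ extends over the traces. We obtain a manifold $N$ with fundamental group $\pi$ and an admissible action, which is bordant to $M$ over $B\pi$.

By general position, a copy of $\C P^1\subset S^1\times\C P^2$ is untouched by the surgeries. So the universal covering of $N$ is non-spin. Finally, $N$ has a fixed circle with normal weights $(1,1)$, and there we can form equivariant connected sums with $S^2\times S^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Proposition~\ref{models} and Lemma~\ref{bordism}, $M$ is the result of surgery on a framed 2-link $S$ in a closed manifold $N_r$ with an admissible action. By general position $S$ misses the fixed circles.

The normal bundle of a fixed circle is a sum of complex weight bundles, so it is equivariantly trivial. Thus the circle has a small invariant neighborhood $S^1\times B^4$, disjoint from $S$, on which the action is linear in the second factor. We take these neighborhoods as charts, with the rotation of the first factor. Together with the complement $V_0$ of the fixed circles they form a circle atlas on $N_r$.

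The link $S$ lies in the pure part of $V_0$, where the action is tame. By Theorem~\ref{surgery}, $M$ has a circle atlas, and by Theorem~\ref{CG}, $\MinVol(M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We show by induction on $k$ that $\partial W$ has a circle atlas. We may assume that $W$ is connected. By Proposition~\ref{split}, $W$ is obtained by attaching $(k+1)$-handles to $V\times D^2$, where $V^{2k}$ has handles of index $\le k$. If $k\ge3$, then $\partial V$ has a circle atlas by induction.

If $k=2$, attach a new 2-handle to $V$ along the 0-framed meridian of each of its 2-handles. The boundary becomes a connected sum of copies of $S^1\times S^2$, so it has a circle atlas. In $\partial(V\times D^2)$ the framed meridians bound disjoint framed disks, namely copies of the cocores. Hence the new handles of $V\times D^2$ can be cancelled by 3-handles. So for $k=2$ we may also assume that $\partial V$ has a circle atlas.

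Now $\partial W$ is obtained from $\partial(V\times D^2)$ by surgery on a framed $k$-link. For an open arc $I\subset S^1$, the complement of $\Int V\times I$ in $\partial(V\times D^2)$ is a regular neighborhood of a complex of dimension $\le k$. Since $k+k<2k+1$, the link can be isotoped into $\Int V\times I$. It remains to apply Proposition~\ref{book} and Theorems~\ref{surgery} and~\ref{CG}.
\end{proof}

\begin{cor}
The minimal volume is zero for

{\rm(1)} every closed simply connected 5-manifold;

{\rm(2)} every Stein fillable manifold of dimension $\ge5$;

{\rm(3)} every closed simply connected 7-manifold with torsion free $\pi_2$.
\end{cor}

\begin{proof}
(1) The non-spin case follows from Theorem~\ref{A}, since a simply connected manifold is inessential. The spin case is in~\cite{PP}.

(2) A Stein domain of real dimension $2k+2$ is built from handles of index $\le k+1$, so Theorem~\ref{B} applies.

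(3) Bowden, Crowley and Stipsicz~\cite{BCS} proved that these manifolds are Stein fillable.
\end{proof}

\bigskip
\noindent\textbf{Question:} Does every closed simply connected 7-manifold with torsion in $\pi_2$ have a polarized $T$-structure?

\medskip
\noindent\textbf{Remark:} By Theorem~\ref{surgery}, it would suffice to obtain such a manifold by surgery on a 3-link which lies in the pure part of a free chart of some circle atlas. What is missing is a 7-dimensional analog of Proposition~\ref{models} for bordism over the normal 2-type.

\end{document}
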